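\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}

\title[Volume growth and scalar curvature]{Volume growth under scalar curvature lower bounds: the full range of exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how fast the scalar curvature of a complete $n$-manifold with non-negative Ricci curvature can tend to infinity, and we find the optimal order of volume growth under every power lower bound for the scalar curvature. This extends a theorem of Munteanu--Wang and Chodosh--Li--Stryker to all dimensions. The proof uses an almost monotone quantity built from the entropy of the heat kernel at three different scales.
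\end{abstract}

\maketitle

\section{Introduction}

Munteanu--Wang \cite{MW} and Chodosh--Li--Stryker \cite[Theorem 1.1]{CLS} proved two facts about complete noncompact $3$-manifolds with $\Ric_g\geq 0$: the scalar curvature cannot tend to infinity, and a bound $R_g\geq d(\cdot,x_0)^{-\alpha}$ with $0\leq\alpha<2$ forces volume growth of order at most $1+\alpha$. In higher dimensions the first statement is false, so negative values of $\alpha$ occur. The purpose of this note is to find the optimal form of both statements in every dimension. For $n\geq 3$ set
\[
\alpha_n:=1-\sqrt{\frac{n-1}{2}}
\]
and
\[
\gamma(n,\alpha):=
\begin{cases}
n-2+\alpha, & 0\leq\alpha<2,\\[3pt]
\alpha+\dfrac{n-1}{2}+\dfrac12\sqrt{(n-3)\big(n-1-2(1-\alpha)^2\big)}, & \alpha_n\leq\alpha<0.
\end{cases}
\]

\begin{theorem}\label{thm:main}
Let $(M^n,g)$, $n\geq3$, be complete, connected and noncompact with $\Ric_g\geq0$, and let $x_0\in M$. Then
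\begin{equation}\label{eq:scal_growth}
\liminf_{d(x,x_0)\to\infty} d(x,x_0)^{\alpha_n}R_g(x)\leq\frac{C(n)}{\vol(B_1(x_0))}.
\end{equation}
Suppose in addition that, for some real number $\alpha<2$,
\begin{equation}\label{eq:scal_bound}
R_g(x)\geq d(x,x_0)^{-\alpha}
\end{equation}
outside a compact set. Then $\alpha\geq\alpha_n$, and there is $C=C(\alpha,x_0,M,g)$ with
\begin{equation}\label{eq:vol_growth}
\vol(B_r(x_0))\leq Cr^{\gamma(n,\alpha)}
\end{equation}
for all $r\geq1$, except that when $n\geq4$ and $\alpha=\alpha_n$ the bound is
\begin{equation}\label{eq:endpoint}
\vol(B_r(x_0))\leq Cr^{\gamma(n,\alpha_n)}e^{C\sqrt{\log r}}.
\end{equation}
\end{theorem}

All of the exponents are sharp, including the power $1/2$ of $\log r$ in \eqref{eq:endpoint}; see Section \ref{sec:sharp}. Since $\alpha_3=0$, the case $n=3$ is the theorem in \cite{CLS}.

The new statements are \eqref{eq:scal_growth} for $n\geq4$ and the volume bounds for $\alpha<0$. The growth order $n-2$ under $R_g\geq1$ was conjectured by Gromov \cite{Gromov} and proved independently by Ge \cite{Ge}, Kong--Zhu \cite{KZ} and Antonelli \cite{Antonelli}. The range $0\leq\alpha<2$ of \eqref{eq:vol_growth} is due to Qin \cite{Qin}. For $\alpha<0$, the best earlier bounds known to us follow from the local estimate of Hu--Huang--Liu \cite{HHL} (Lemma \ref{lem:local} below). It gives the growth order $n-2+\alpha$ and hence, as volume grows at least linearly, $\alpha\geq3-n$. Theorem \ref{thm:main} strictly improves both for every $n\geq4$. For example, $R_g\geq d(\cdot,x_0)$ is possible exactly when $n\geq9$, and for $n=11$ it forces growth of order at most $6$ rather than $8$.

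The exponents have a simple explanation. For a multiply warped end with warping functions $t^{p_1},\dots,t^{p_{n-1}}$, the radial Ricci curvature is non-negative exactly when $\sum p_i(1-p_i)\geq0$. One expects \eqref{eq:scal_bound} to force two of the $p_i$ to be at most $\alpha/2$. If two equal $\alpha/2$ and the others equal $b$, the condition becomes
\begin{equation}\label{eq:K}
K(b):=(n-3)b(1-b)+\alpha\Big(1-\frac\alpha2\Big)\geq0 .
\end{equation}
For $\alpha<0$ this is solvable exactly when $\alpha\geq\alpha_n$, and then $\gamma(n,\alpha)=1+\alpha+(n-3)b$ for the largest solution $b$. The difficulty is that the lengths $r^{\alpha/2}$ and $r^b$ are invisible in the asymptotic cones of $M$, and that \eqref{eq:scal_growth} and \eqref{eq:vol_growth} allow only a bounded total error over infinitely many scales.

We measure these lengths by the volumes of small balls centered at points distributed according to the heat kernel from $x_0$. The heat kernel entropy (cf.\ \cite{Ni}) and the Fisher tensor were brought to the volume growth problem by Ge \cite{Ge}; see also \cite{KZ}. The idea of controlling small balls along a flow by an $L^2$ Hessian bound comes from Colding--Naber \cite{CN}, and the divergence identity in Claim 1 below is an entropy analogue of one due to Brena--Gigli--Honda--Zhu \cite{BGHZ}. The main new point is that the tensor in this identity, once averaged over scales in a suitable way, satisfies the same quadratic bounds as an orthogonal projection, up to summable errors.

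\section{Proof of main result}

Throughout, $(M^n,g)$ is as in Theorem \ref{thm:main} and $V(x,r):=\vol(B_r(x))$. Unless stated otherwise, $C$ depends only on $n$. We write $H_t(x,y)$ for the heat kernel, $h_t:=\log H_t$, and $P_t$ for the heat semigroup. The facts that we use about them are collected in Appendix \ref{app}. We identify $2$-tensors with endomorphisms, use Hilbert--Schmidt norms, and write $I$ for the identity. The Bishop--Gromov and Calabi--Yau inequalities (cf.\ \cite[Chapter I]{SY}) give
\begin{equation}\label{eq:BG}
(\varrho/r)^n\leq\frac{V(x,\varrho)}{V(x,r)}\leq C\varrho/r\qquad(0<\varrho\leq r).
\end{equation}

Scalar curvature enters only through the following local form of Gromov's conjecture, which is \cite[Corollary 2.3]{HHL} with $\eta=1/2$.

\begin{lemma}[local volume bound]\label{lem:local}
If $R_g\geq\Lambda>0$ on at least half of $B_r(x)$ by volume, then $V(x,r)\leq C\Lambda^{-1}r^{n-2}$.
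\end{lemma}

Most of the work goes into the next estimate, which uses only $\Ric_g\geq0$. It limits how much small balls can collapse at a typical point at distance $r$.

\begin{lemma}\label{lem:main}
Let $c<b<1$ and $\theta=(b+c)/2$. For all $r\geq1$,
\begin{multline*}
(2b-1)\log V(x_0,r)+(1-2c)\log V(x_0,1)\\
\leq 2(b-c)\int_M H_{r^2}(x_0,x)\log V(x,r^\theta)\,dx+\big(nc^2-(1-b)^2\big)\log r+C(n,b,c),
\end{multline*}
where $C(n,b,c)$ is locally bounded in $(b,c)$.
\end{lemma}

\begin{proof}
The entropy and the Fisher tensor are
\[
S_t(x):=-\int H_t(x,y)h_t(x,y)\,dy,\qquad
G_t(x):=2t\int H_t(x,y)\,\nabla_xh_t\otimes\nabla_xh_t\,dy .
\]
By Proposition \ref{prop:entropy}, $S_t=\log V(\cdot,\sqrt t)+O(1)$ and $0\leq G_t\leq I$. For $0<u<t$ we always write $u':=t-u$. Define
\begin{align*}
\Phi_{t,u}(x)&:=\iint H_u(x,y)H_{u'}(x,z)\,h_t(y,z)\,dy\,dz,\\
Q_{t,u}(x)&:=2t\iint\nabla_xH_u(x,y)\otimes\nabla_xH_{u'}(x,z)\,h_t(y,z)\,dy\,dz,
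\end{align*}
and
\[
\Psi_t:=\frac12\int_0^t\Phi_{t,u}\,du,\qquad Q_t:=\frac1t\int_0^tQ_{t,u}\,du .
\]
The tensor $Q_t$ is symmetric, since $Q_{t,u'}$ is the transpose of $Q_{t,u}$. It should be thought of as the projection onto the directions that are not collapsed at scale $\sqrt t$.

Set $F(x,z):=\nabla P_u\big(h_t(\cdot,z)\big)(x)$, so that
\begin{equation}\label{eq:QF}
Q_{t,u}(x)=2t\int F(x,z)\otimes\nabla_xH_{u'}(x,z)\,dz .
\end{equation}
By \eqref{eq:logH}--\eqref{eq:BE},
\begin{equation}\label{eq:Fbound}
|F(x,z)|\leq\frac{C}{\sqrt t}\Big(1+\frac{d(x,z)}{\sqrt t}\Big),\qquad
|Q_{t,u}|\leq C\sqrt{t/u'},\qquad|\nabla\Phi_{t,u}|\leq\frac C{\sqrt t}.
\end{equation}
The product rule and $\Delta P_u=P_u\Delta$ give
\begin{equation}\label{eq:trace}
\tr Q_{t,u}=t\Delta\Phi_{t,u}-t\iint H_u(x,y)H_{u'}(x,z)(\Delta_y+\Delta_z)h_t(y,z)\,dy\,dz .
\end{equation}
The last term is bounded by \eqref{eq:logH}. Therefore
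\begin{equation}\label{eq:Qbound}
|Q_t|+t^{-1/2}|\nabla\Psi_t|+|\Delta\Psi_t|\leq C .
\end{equation}

\medskip
\noindent\emph{Claim 1}. $\Div Q_t=\nabla(S_t+\Delta\Psi_t)$ in the sense of distributions.

\begin{proof}
Let $p=H_u(\cdot,y)$ and $q=H_{u'}(\cdot,z)$. Since $\partial_up=\Delta p$ and $\partial_uq=-\Delta q$,
\begin{align*}
\partial_u(q\nabla p-p\nabla q)
&=\nabla(q\Delta p+p\Delta q)-2(\Delta p\,\nabla q+\Delta q\,\nabla p)\\
&=\nabla\Delta(pq)-2\Div(\nabla p\otimes\nabla q+\nabla q\otimes\nabla p).
\end{align*}
Thus $Y_u:=\iint(q\nabla p-p\nabla q)h_t(y,z)\,dy\,dz$ satisfies
\[
\partial_uY_u=\nabla\Delta\Phi_{t,u}-t^{-1}\Div(Q_{t,u}+Q_{t,u'}).
\]
As $u\to0$ we have $\Phi_{t,u}\to-S_t$ and $\iint p\nabla q\,h_t\to-\nabla S_t$, pointwise and locally boundedly. Hence $Y_u=\nabla\Phi_{t,u}-2\iint p\nabla q\,h_t$ tends to $\nabla S_t$ as a distribution. Since $Y_{u'}=-Y_u$, it tends to $-\nabla S_t$ as $u\to t$. Integrating over $u\in(0,t)$ gives $-2\nabla S_t=2\nabla\Delta\Psi_t-2\Div Q_t$.
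\end{proof}

Next we show that $Q_t$ acts as the identity on the directions that are visible at larger scales.

\medskip
\noindent\emph{Claim 2}. For $o\in M$, $t,T>0$ and $\rho=H_T(o,\cdot)$,
\[
\int e^{d(o,x)/\sqrt T}\,|(I-Q_t)\nabla\rho|\,dx\leq\frac C{\sqrt T}\min\{1,(t/T)^{1/4}\}.
\]

\begin{proof}
By \eqref{eq:Qbound} we may assume that $t/T$ is smaller than a given dimensional constant. Let $f=\log\rho$ and, as in Proposition \ref{prop:score},
\[
e_s(x,y):=\langle\nabla f(x),\nabla_xh_s(x,y)\rangle-\frac{f(y)-f(x)}{2s}.
\]
Adding the expressions for $e_u(x,y)$ and $e_u(y,x)$, we get
\[
\langle\nabla f(x),\nabla_xH_u\rangle=\big(e_u(x,y)+e_u(y,x)\big)H_u-\langle\nabla f(y),\nabla_yH_u\rangle .
\]
In the definition of $Q_{t,u}(x)$ we may replace $h_t(y,z)$ by $\tilde h:=h_t(y,z)+\log V(x,\sqrt t)$, and \eqref{eq:gauss} gives $|\tilde h|\leq C(1+d(x,y)^2/t+d(x,z)^2/t)$. Insert the preceding identity, integrate by parts in $y$, and use
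\[
\langle\nabla f(y),\nabla_yh_t(y,z)\rangle=e_t(y,z)+\frac{f(z)-f(y)}{2t}.
\]
The term $f(y)$ drops out because $\int\nabla_xH_{u'}(x,z)\,dz=0$. We obtain
\begin{multline}\label{eq:Qf}
Q_{t,u}(\nabla f,\cdot)-\nabla P_{u'}f\\
=2t\iint H_u(x,y)\nabla_xH_{u'}(x,z)\Big[\big(e_u(x,y)+e_u(y,x)+\Delta f(y)\big)\tilde h+e_t(y,z)\Big]dy\,dz .
\end{multline}
Let $d\pi=H_u(x,y)H_{u'}(x,z)\,dx\,dy\,dz$. By Proposition \ref{prop:score}, \eqref{eq:logH} and the semigroup property,
\[
\int\Big[\rho(x)e_u(x,y)^2+\rho(y)\big(e_u(y,x)^2+(\Delta f(y))^2+e_t(y,z)^2\big)\Big]d\pi\leq Cu^{-1/2}T^{-3/2}.
\]
Integrating the gradient bound in \eqref{eq:logH} along a geodesic shows that, for $t/T$ small,
\[
\log\frac{\rho(x)}{\rho(y)}\leq C+\frac{d(o,x)^2}{10T}+\frac{d(x,y)^2}{10t}.
\]
Hence, by \eqref{eq:logH} and \eqref{eq:moment},
\[
\int e^{2d(o,x)/\sqrt T}\rho(x)\Big(1+\frac{\rho(x)}{\rho(y)}\Big)|\nabla_xh_{u'}(x,z)|^2(1+|\tilde h|)^2\,d\pi\leq\frac C{u'}.
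\]
By Cauchy--Schwarz, the norm of \eqref{eq:Qf} in $L^1(e^{d(o,x)/\sqrt T}\rho\,dx)$ is at most $Ct(u')^{-1/2}u^{-1/4}T^{-3/4}$. The average of this over $u\in(0,t)$ is $Ct^{1/4}T^{-3/4}$. Finally, $\nabla P_{u'}f-\nabla f$ has norm at most $C\sqrt t/T$ in the same space, by Proposition \ref{prop:score}.
\end{proof}

For the next two claims, let $\lambda>0$ be a function such that $\int\lambda\leq2$ and $\log\lambda$ is $\kappa$-Lipschitz, with $\kappa>0$. Let $\langle\cdot,\cdot\rangle_\lambda$ and $\|\cdot\|_\lambda$ denote the inner product and norm of tensor fields in $L^2(\lambda\,dx)$, and set
\[
k(t):=\int\lambda\tr G_t\in[0,2n].
\]

\medskip
\noindent\emph{Claim 3}. If $\kappa\sqrt t\leq1/2$, then for all $u\in(0,t)$ and $s>0$,
\[
|\langle I,Q_{t,u}\rangle_\lambda-k(t)|\leq C\kappa\sqrt t,\qquad
|\langle I-Q_s,Q_t\rangle_\lambda|\leq C(s/t)^{1/4}.
\]

\begin{proof}
Integrate \eqref{eq:trace} against $\lambda(x)$. The first term is $O(\kappa\sqrt t)$, by \eqref{eq:Fbound} and an integration by parts. In the term with $\Delta_yh_t$ we replace $\lambda(x)$ by $\lambda(y)$. This costs $O(\kappa\sqrt t)$, since $|\lambda(y)-\lambda(x)|\leq\kappa d(x,y)e^{\kappa d(x,y)}\lambda(x)$. After integration in $x$ the term becomes
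\[
-t\iint\lambda(y)H_t\,\Delta_yh_t\,dy\,dz=t\iint\lambda(y)H_t\,|\nabla_yh_t|^2\,dy\,dz=\frac{k(t)}2,
\]
because $\int\Delta_yH_t(y,z)\,dz=0$. The term with $\Delta_zh_t$ is symmetric. This proves the first inequality.

By \eqref{eq:Fbound}, $\lambda(x)|F(x,z)|\leq Ct^{-1/2}\lambda(z)e^{d(x,z)/\sqrt{u'}}$. So \eqref{eq:QF} and Claim 2, with $o=z$ and $T=u'$, give
\[
|\langle I-Q_s,Q_{t,u}\rangle_\lambda|\leq C(t/u')^{1/2}(s/u')^{1/4}.
\]
Averaging over $u$ proves the second inequality.
\end{proof}

We now average over scales. For $\varrho>0$ and any quantity $X_t$ depending on $t$, put
\[
\overline X_\varrho:=\int_\R w(\xi)X_{\varrho^2e^\xi}\,d\xi,\qquad w(\xi):=\tfrac1{40}e^{-|\xi|/20}.
\]

\medskip
\noindent\emph{Claim 4}. If $\kappa\varrho\leq1/4$, then $\|\overline Q_\varrho\|_\lambda^2\leq\overline k_\varrho+C(\kappa\varrho)^{1/20}$.

\begin{proof}
Let $\eps=(\kappa\varrho)^{1/20}$ and $t_*=\varrho/\kappa$. Let $\E$ denote expectation when $\xi$ has density $w$, $t=\varrho^2e^\xi$, and $u$ is uniform in $(0,t)$. The event $t>t_*$ has probability $\eps/2$, and on its complement $\kappa\sqrt t\leq\min\{\eps,1/2\}$. Write $G=G_{u'}$. We first factor $Q_{t,u}$ through $G^{1/2}$.

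Suppose $t\leq t_*$ and fix $x$. With respect to $H_{u'}(x,z)\,dz$, the function $\sqrt{2u'}\,\nabla_xh_{u'}(x,z)$ has mean zero and covariance $G(x)$. It therefore equals $G^{1/2}\zeta(z)$, where the nonzero components of $\zeta$ in an eigenbasis of $G(x)$ are orthonormal and have mean zero. By \eqref{eq:QF},
\[
Q_{t,u}=ZG^{1/2},\qquad Z:=\frac{2t}{\sqrt{2u'}}\int H_{u'}(x,z)\,F(x,z)\otimes\zeta(z)\,dz .
\]
Bessel's inequality and the Poincar\'e inequality in \eqref{eq:BE} give
\[
|Z|^2\leq4t^2\int H_{u'}(x,z)|\nabla_zF|^2\,dz .
\]
Apply the gradient estimate in \eqref{eq:BE} to each component of $\nabla_zh_t(\cdot,z)$, and then Cauchy--Schwarz, to get
\[
|\nabla_zF|^2\leq P_u(\lambda^{-1})(x)\int H_u(x,y)\lambda(y)|\nabla_y\nabla_zh_t|^2\,dy .
\]
Moreover $\lambda P_u(\lambda^{-1})\leq\int H_u(x,y)e^{\kappa d(x,y)}dy\leq1+C\eps$. Integrating in $x$ and using Proposition \ref{prop:entropy}(3), we find for almost every $t\leq t_*$
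\[
\|Z\|_\lambda^2\leq(1+C\eps)\,4t^2\iint\lambda(y)H_t|\nabla_y\nabla_zh_t|^2\,dy\,dz=(1+C\eps)\big(k(t)-tk'(t)\big).
\]

For $t>t_*$ set $Z:=G^{1/2}$. By \eqref{eq:Qbound}, $\E(ZG^{1/2})=\overline Q_\varrho+O(\eps)$ pointwise. In integrals over $\xi$, we evaluate $k$ at $\varrho^2e^\xi$. An integration by parts in $\xi$ and Claim 3 give
\begin{equation}\label{eq:Z}
\E\|Z\|_\lambda^2\leq\overline k_\varrho+\int w'k\,d\xi+C\eps,\qquad
\E\langle Z,G^{1/2}\rangle_\lambda=\overline k_\varrho+O(\eps).
\end{equation}
The variable $\log(u'/\varrho^2)$ has density $\tilde w(\xi)=\int_0^1w(\xi-\log a)\,da$. Put
\[
\tilde k:=\E\|G^{1/2}\|_\lambda^2=\int\tilde wk\,d\xi,\qquad D:=\int\tilde w\,|k-\tilde k|\,d\xi .
\]

On random tensor fields, consider the quadratic form
\[
\mathcal Q(Y):=\E\|Y\|_\lambda^2-\|\E(YG^{1/2})\|_\lambda^2 .
\]
Since $0\leq G\leq I$, we have $0\leq\mathcal Q(Y)\leq\E\|Y\|_\lambda^2$, and so
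\[
\mathcal Q(G^{1/2})\leq2\mathcal Q(Z)+2\E\|Z-G^{1/2}\|_\lambda^2 .
\]
For the same reason, $\langle G_{u'},G_{u''}\rangle_\lambda\leq\min\{k(u'),k(u'')\}$. Taking $u''$ to be an independent copy of $u'$, we get
\[
\mathcal Q(G^{1/2})\geq\tfrac12\E|k(u')-k(u'')|\geq\tfrac12D .
\]
Combining these inequalities with \eqref{eq:Z},
\begin{align*}
\|\overline Q_\varrho\|_\lambda^2
&\leq\E\|Z\|_\lambda^2-\mathcal Q(Z)+C\eps\\
&\leq2\E\|Z\|_\lambda^2-2\E\langle Z,G^{1/2}\rangle_\lambda+\tilde k-\tfrac14D+C\eps\\
&\leq\overline k_\varrho+\int(2w'+\tilde w-w)(k-\tilde k)\,d\xi-\tfrac14D+C\eps .
\end{align*}
Finally, $\log w$ is $\frac1{20}$-Lipschitz, so $\frac{20}{21}w\leq\tilde w\leq\frac{20}{19}w$. It follows that $|2w'+\tilde w-w|\leq(\frac{21}{200}+\frac1{20})\tilde w\leq\frac14\tilde w$, and the last integral is at most $D/4$.
\end{proof}

We can now derive the almost monotone quantity. For the rest of the proof, the constants $C$, $r_0$ and $\sigma>0$ may depend on $n,b,c$, locally uniformly in $(b,c)$. For $r\geq r_0$ let
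\[
T=r^2,\qquad\rho=H_T(x_0,\cdot),\qquad f=\log\rho,\qquad A=-2T\nabla^2f,\qquad J=2T\int|\nabla f|^2\rho .
\]
Set
\[
\delta_1=b-c,\quad\delta_2=1-b,\quad\theta_1=\frac{b+c}2,\quad\theta_2=\frac{1+b}2,\quad\varrho_i=r^{\theta_i},
\]
so that $\theta_1<\theta_2<1$, and define
\[
N_0(r):=S_T(x_0),\qquad N_i(r):=\int\overline S_{\varrho_i}\,\rho\quad(i=1,2).
\]
A dot denotes $r\frac d{dr}$. By Proposition \ref{prop:entropy}(4), $\dot N_0=J=\int\rho\tr A$ and
\begin{equation}\label{eq:bochner}
\int_{r_0}^r\Big(\int|A|^2\rho-J\Big)\frac{dr}r\leq C .
\end{equation}
In particular $\nabla^2\rho\in L^1$ for almost every $r$, and we work with such $r$.

We use the weight
\[
\lambda:=\max\Big\{\rho,\ \frac{e^{-d(x_0,\cdot)/r}}{rV(x_0,r)}\Big\}.
\]
Then $\lambda\geq\rho$ and $\int(\lambda-\rho)\leq C/r$. Where $\lambda=\rho$, \eqref{eq:gauss} gives $d(x_0,\cdot)\leq Cr\sqrt{\log r}$. So by \eqref{eq:logH} we may take $\kappa=Cr^{-1}\sqrt{\log r}$. Write $Q^i=\overline Q_{\varrho_i}$ and $k_i=\overline k_{\varrho_i}$. Each of $\varrho_i/r$, $\kappa\varrho_i$ and $\varrho_1/\varrho_2$ is bounded by a negative power of $r$. To average error terms against $w$, we use that they are bounded, that $\min\{1,a^{1/4}\}\leq a^{1/40}$, and that $\int we^{|\xi|/40}<\infty$. Claims 3 and 4 then give
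\[
\langle I,Q^i\rangle_\lambda=k_i+O(r^{-\sigma}),\qquad
\langle Q^1,Q^2\rangle_\lambda=k_2+O(r^{-\sigma}),\qquad
\|Q^i\|_\lambda^2\leq k_i+Cr^{-\sigma}.
\]
Consequently the tensor $W:=cI+\delta_1Q^1+\delta_2Q^2$ satisfies
\begin{equation}\label{eq:W}
\int|W|^2\rho\leq\|W\|_\lambda^2\leq nc^2+2\delta_1\theta_1k_1+2\delta_2\theta_2k_2+Cr^{-\sigma}.
\end{equation}

To differentiate $N_i$, test Claim 1 with cutoffs of $\nabla\rho$. Since $2T\nabla^2\rho=(2T\nabla f\otimes\nabla f-A)\rho$, this gives
\[
2T\int S_t\Delta\rho=2T\int Q_t(\nabla f,\nabla f)\rho-\int\langle A,Q_t\rangle\rho-2T\int\Delta\Psi_t\,\Delta\rho .
\]
Let $\eta=\min\{1,(t/T)^{1/4}\}$. By Claim 2 and \eqref{eq:logH}, the first term on the right is $J+O(\eta)$. The last term is $O(\eta)$ by \eqref{eq:Qbound} and \eqref{eq:L1}, after an integration by parts when $t\leq T$. In the same way, Proposition \ref{prop:entropy}(1),(2) give
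\[
\int2t\,\partial_tS_t\,\rho=\int(\tr G_t+2t\Delta S_t)\rho=k(t)+O(\eta+r^{-1}).
\]
Averaging these two identities over $t$, we obtain
\begin{equation}\label{eq:Ndot}
\dot N_i=J-\int\langle A,Q^i\rangle\rho+\theta_ik_i+O(r^{-\sigma}),\qquad i=1,2.
\end{equation}

Now use $|A|^2\geq2\langle A,W\rangle-|W|^2$ together with \eqref{eq:W} and \eqref{eq:Ndot}. The terms containing $k_i$ cancel. Since $c+\delta_1+\delta_2=1$, we are left with
\[
\int|A|^2\rho-J\geq\dot N_0-2\delta_1\dot N_1-2\delta_2\dot N_2-nc^2-Cr^{-\sigma}.
\]
By \eqref{eq:bochner}, the quantity $N_0-2\delta_1N_1-2\delta_2N_2-nc^2\log r$ exceeds its value at $r_0$ by at most $C$.

It remains to express this in terms of volumes. By Proposition \ref{prop:entropy}(1) and \eqref{eq:BG},
\[
N_0=\log V(x_0,r)+O(1),\qquad N_i=\int\rho(x)\log V(x,\varrho_i)\,dx+O(1).
\]
At $r=r_0$ all three equal $\log V(x_0,1)+O(1)$. Hence
\[
\log V(x_0,r)+(1-2c)\log V(x_0,1)\leq2\delta_1N_1+2\delta_2N_2+nc^2\log r+C .
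\]
By \eqref{eq:BG} again, $V(x,\varrho_2)\leq C(\varrho_2/r)(1+d(x,x_0)/r)^nV(x_0,r)$, so
\[
N_2\leq\log V(x_0,r)-\tfrac12(1-b)\log r+C .
\]
This proves the lemma for $r\geq r_0$. For $1\leq r\leq r_0$ it follows directly from \eqref{eq:BG}.
\end{proof}

The theorem follows by combining the two lemmas.

\begin{proof}[Proof of Theorem \ref{thm:main}]
If \eqref{eq:scal_bound} holds with $0\leq\alpha<2$, then $R_g\geq r^{-\alpha}$ on at least half of $B_r(x_0)$ for large $r$, and Lemma \ref{lem:local} gives \eqref{eq:vol_growth}.

Suppose now that $\alpha\leq0$, $\Lambda>0$, and $R_g\geq\Lambda\,d(\cdot,x_0)^{-\alpha}$ outside $B_{r_1}(x_0)$. Let $c=\alpha/2$, $b\in[\frac12,1)$ and $\theta=(b+c)/2<1/2$. If $d(x,x_0)\geq2\max\{r^\theta,r_1\}$, then Lemma \ref{lem:local} gives
\[
\log V(x,r^\theta)\leq(n-2)\theta\log r+\alpha\log d(x,x_0)-\log\Lambda+C(n,\alpha).
\]
At the remaining points we use $\log V(x,r^\theta)\leq n\theta\log r+C$. By \eqref{eq:gauss} and \eqref{eq:BG}, the measure $H_{r^2}(x_0,x)\,dx$ gives $B_{ar}(x_0)$ mass at most $Ca$ for every $a>0$. So the remaining points have mass $O(r^{-1/2})$, and, using also \eqref{eq:moment}, the mean of $|\log(d(x,x_0)/r)|$ is at most $C$. Thus for all large $r$, uniformly in $b$,
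\[
\int H_{r^2}(x_0,x)\log V(x,r^\theta)\,dx\leq\big((n-2)\theta+\alpha\big)\log r-\log\Lambda+C(n,\alpha).
\]
Insert this in Lemma \ref{lem:main} and rearrange. With $K$ as in \eqref{eq:K}, we find that for all large $r$
\begin{multline}\label{eq:final}
(2b-1)\log\frac{V(x_0,r)}{r^{1+\alpha+(n-3)b}}+(1-\alpha)\log V(x_0,1)+(2b-\alpha)\log\Lambda\\
\leq K(b)\log r+C(n,\alpha,b),
\end{multline}
where the constant is locally bounded in $b$. Note that
\[
K(b)=\frac{n-1}4-\frac{(1-\alpha)^2}2-(n-3)\Big(b-\frac12\Big)^2 .
\]

Take $\alpha=\alpha_n$ and $b=1/2$. Then $K(b)=0$, and \eqref{eq:final} reads $\Lambda V(x_0,1)\leq C(n)$. This proves \eqref{eq:scal_growth}. In particular, \eqref{eq:scal_bound} forces $\alpha\geq\alpha_n$.

From now on assume \eqref{eq:scal_bound} and take $\Lambda=1$. If $\alpha_n<\alpha<0$, then $K(1/2)>0>K(1)$, so $K$ has a root $b\in(\frac12,1)$. For this root $1+\alpha+(n-3)b=\gamma(n,\alpha)$, and \eqref{eq:final} gives \eqref{eq:vol_growth}.

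If $\alpha=\alpha_n<0$, take $b=\frac12+\eps$ with $0<\eps\leq\frac14$. Then \eqref{eq:final} becomes
\[
2\eps\log\frac{V(x_0,r)}{r^{\gamma(n,\alpha_n)}}\leq(n-3)\eps^2\log r+C(x_0,M,g).
\]
The choice $\eps=(\log r)^{-1/2}$ gives \eqref{eq:endpoint}.
\end{proof}

\section{Sharpness of main result}\label{sec:sharp}

For $0\leq\alpha<2$, the order $n-2+\alpha$ is attained by $S^2\times\R^{n-2}$ and by the examples in \cite[Section 3]{CLS} and \cite[Section 2]{Qin}. So let $n\geq4$ and $\alpha_n\leq\alpha<0$. Put $m=n-3$ and $c=\alpha/2$, and let $b\in[\frac12,1)$ solve $K(b)=0$, that is, $mb(1-b)+2c(1-c)=0$.

On $\R^{m+1}\times S^2$ take a doubly warped metric of the kind used by Nabonnand \cite{Nabonnand} and Wei \cite{Wei}:
\[
g=dt^2+\varphi^2g_{S^m}+\psi^2g_{S^2},\qquad\varphi=t(1+t^2)^{(b-1)/2},\qquad\psi=\delta(1+t^2)^{c/2}.
\]
It is smooth and complete. Its Ricci eigenvalues in the directions of $\partial_t$, $S^m$ and $S^2$ are
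\begin{align*}
\mu_0&=-m\frac{\varphi''}\varphi-2\frac{\psi''}\psi,\\
\mu_1&=-\frac{\varphi''}\varphi+(m-1)\frac{1-(\varphi')^2}{\varphi^2}-2\frac{\varphi'\psi'}{\varphi\psi},\\
\mu_2&=-\frac{\psi''}\psi+\frac{1-(\psi')^2}{\psi^2}-m\frac{\varphi'\psi'}{\varphi\psi}.
\end{align*}
We have
\[
-\frac{\varphi''}\varphi=\frac{(1-b)(3+bt^2)}{(1+t^2)^2},\qquad
\frac{\psi''}\psi=\frac{c+c(c-1)t^2}{(1+t^2)^2},
\]
so the choice of $b$ gives
\[
\mu_0=\frac{3m(1-b)-2c}{(1+t^2)^2}>0 .
\]
Since $\varphi''/\varphi<0$, $0<\varphi'\leq1$ and $\psi'\leq0$, we also have $\mu_1>0$. The difference $\mu_2-\psi^{-2}$ is bounded independently of $\delta$, and $\psi\leq\delta$, so $\mu_2\geq\frac12\psi^{-2}$ for small $\delta$. Thus $\Ric_g>0$ and $R_g\geq\psi^{-2}\geq\delta^{-2}t^{-\alpha}$. As $d(\cdot,x_0)=t+O(1)$, the bound \eqref{eq:scal_bound} holds, and for large $r$
\[
\vol(B_r(x_0))\asymp\int_0^r\varphi^m\psi^2\,dt\asymp r^{1+mb+\alpha}=r^{\gamma(n,\alpha)}.
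\]
Hence \eqref{eq:vol_growth} is sharp. For $\alpha=\alpha_n$ the left side of \eqref{eq:scal_growth} is positive, so the exponent there is sharp as well.

Finally, let $\alpha=\alpha_n$, so that $b=1/2$, and fix $0<\beta<1/2$. Let $\chi(t)$ be a cutoff equal to $0$ on $[0,2]$ and to $1$ on $[3,\infty)$. Replace $\varphi$ and $\psi$ by
\[
\varphi\exp\big(\eps\chi(\log t)^\beta\big)\qquad\text{and}\qquad\psi\exp\big(-\eps\chi(\log t)^{2\beta-1}\big).
\]
The original functions satisfy $t\varphi'/\varphi=\frac12+O(t^{-2})$ and $t\psi'/\psi=c+O(t^{-2})$. So the replacement changes $t^2\mu_0$ by
\[
\eps\big(2(1-2c)(1-2\beta)-m\beta^2\eps+o(1)\big)(\log t)^{2\beta-2}
\]
as $t\to\infty$, uniformly in $\eps\in(0,1]$. For small $\eps$ this is positive on an interval $[t_0,\infty)$ independent of $\eps$. After increasing $t_0$, the conditions used above for $\mu_1$ and $\mu_2$ also persist on this interval. On the compact region $t\leq t_0$, the Ricci curvature remains positive for small $\eps$. The new metric therefore satisfies $\Ric_g>0$ and \eqref{eq:scal_bound}, and
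\[
\vol(B_r(x_0))\asymp r^{\gamma(n,\alpha_n)}e^{m\eps(\log r)^\beta}.
\]
Thus $\sqrt{\log r}$ in \eqref{eq:endpoint} cannot be replaced by any smaller power of $\log r$.

\appendix

\section{Heat kernel estimates}\label{app}

We recall some standard estimates for complete manifolds with $\Ric_g\geq0$. Write $d=d(x,y)$. By Li--Yau \cite{LY}, $P_t1=1$ and
\begin{equation}\label{eq:gauss}
\frac{C^{-1}}{V(x,\sqrt t)}e^{-d^2/3t}\leq H_t(x,y)\leq\frac C{V(x,\sqrt t)}e^{-d^2/5t}.
\end{equation}
The Li--Yau differential Harnack inequality and the noncompact versions \cite{Kotschwar,Wu} of Hamilton's gradient and Laplacian estimates give, in either variable,
\begin{equation}\label{eq:logH}
t|\nabla h_t|^2+t|\partial_th_t|+t|\Delta h_t|\leq C(1+d^2/t).
\end{equation}
From \eqref{eq:gauss} and volume comparison,
\begin{equation}\label{eq:moment}
\int H_t(x,y)e^{d^2/6t}\,dy\leq C .
\end{equation}
The Bakry--\'Emery inequalities \cite[Sections 3.2 and 4.7]{BGL} state that
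\begin{equation}\label{eq:BE}
|\nabla P_t\phi|\leq P_t|\nabla\phi|,\qquad
2t|\nabla P_t\phi|^2\leq P_t(\phi^2)-(P_t\phi)^2\leq2tP_t|\nabla\phi|^2 .
\end{equation}
There are compactly supported cutoffs $0\leq\chi_j\leq1$ with $\chi_j\to1$ and $\sup(|\nabla\chi_j|+|\Delta\chi_j|)\to0$ \cite[Theorem 6.33]{CC}. Using them, \eqref{eq:BE} extends to all $C^1$ functions $\phi$ of polynomial growth, the right sides being possibly infinite. Together with \eqref{eq:gauss}, \eqref{eq:logH} and local parabolic regularity, they also justify our integrations by parts and differentiations under the integral sign.

For $\rho=H_T(o,\cdot)$, \eqref{eq:logH} and the identity $\Delta\rho=P_{T/2}\Delta H_{T/2}(o,\cdot)$ imply
\begin{equation}\label{eq:L1}
T^{1/2}\|\nabla\rho\|_{L^1}+T\|\Delta\rho\|_{L^1}+T^{3/2}\|\nabla\Delta\rho\|_{L^1}\leq C .
\end{equation}

The following properties of $S_t$ and $G_t$ are essentially known (cf.\ \cite{Ni,Ge}).

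\begin{proposition}\label{prop:entropy}
The following hold.
\begin{enumerate}
\item $|S_t-\log V(\cdot,\sqrt t)|+\sqrt t\,|\nabla S_t|+t|\partial_tS_t|+t|\Delta S_t|\leq C$.
\item $0\leq G_t\leq I$ and $2t(\partial_t-\Delta)S_t=\tr G_t$.
\item The function $t\mapsto\tr G_t(x)$ is locally absolutely continuous, and for almost every $t$
\[
\tr G_t(x)-t\,\partial_t\tr G_t(x)=4t^2\int H_t\,|\nabla_x\nabla_yh_t|^2\,dy .
\]
\item Let $\rho=H_T(o,\cdot)$, $f=\log\rho$, $A=-2T\nabla^2f$ and $J=2T\int|\nabla f|^2\rho$. Then $J=2T\partial_TS_T(o)=\int\rho\tr A$, and for $0<T_1<T_2$
\[
\int_{T_1}^{T_2}\Big(\int|A|^2\rho-J\Big)\frac{dT}T\leq C .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
For a unit vector $v\in T_xM$, apply the lower bound for the variance in \eqref{eq:BE} to $\phi=\langle v,\nabla_xh_t(x,\cdot)\rangle$. This gives $G_t(v,v)^2\leq G_t(v,v)$, so $G_t\leq I$. The identity in (2) follows by integrating $(\partial_t-\Delta_x)(-H_th_t)=H_t|\nabla_xh_t|^2$.

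By \eqref{eq:gauss}, $\tilde h:=h_t+\log V(x,\sqrt t)$ is $O(1+d^2/t)$. Since $\nabla S_t=-\int\tilde h\,\nabla_xH_t\,dy$ and $\partial_tS_t=-\int\tilde h\,\partial_tH_t\,dy$, (1) follows from \eqref{eq:logH}, \eqref{eq:moment} and (2).

Both $H_t$ and the components of $\nabla_xH_t$ solve the heat equation in $y$. Hence
\[
(\partial_t-\Delta_y)\big(H_t|\nabla_xh_t|^2\big)=-2H_t|\nabla_x\nabla_yh_t|^2 .
\]
Integrate against $\chi_j(y)$ over a time interval and let $j\to\infty$. The right side has a sign, so it is integrable, and (3) follows.

The identities in (4) are integrations by parts. Bochner's formula reads
\[
(\partial_T-\Delta)(\rho|\nabla f|^2)=-2\rho\big(|\nabla^2f|^2+\Ric_g(\nabla f,\nabla f)\big).
\]
The same cutoff argument gives $T\partial_TJ\leq J-\int|A|^2\rho$. Since $0\leq J\leq C$, this proves (4).
\end{proof}

The next estimate says that the Cram\'er--Rao inequality is nearly an equality for a slowly varying function.

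\begin{proposition}\label{prop:score}
Let $\rho=H_T(o,\cdot)$, $f=\log\rho$ and $0<s\leq T$. Set $\omega=1+d(o,\cdot)^2/T$ and
\[
e_s(x,y)=\langle\nabla f(x),\nabla_xh_s(x,y)\rangle-\frac{f(y)-f(x)}{2s}.
\]
Then
\[
|\nabla P_sf-\nabla f|\leq\frac{C\sqrt s}T\,\omega,\qquad
\iint\rho(x)H_s(x,y)e_s(x,y)^2\,dx\,dy\leq Cs^{-1/2}T^{-3/2}.
\]
\end{proposition}

\begin{proof}
By \eqref{eq:logH}, $|\nabla f|^2+|\Delta f|\leq C\omega/T$. Write $P_sf-f=\int_0^sP_a\Delta f\,da$. This gives $|P_sf-f|\leq Cs\omega/T$. Differentiating the kernel gives $|\nabla P_a\Delta f|\leq Ca^{-1/2}\omega/T$, and the first estimate follows.

Expanding the square and using $G_s\leq I$ and \eqref{eq:BE}, we get
\begin{align*}
2s\int H_se_s^2\,dy
&=G_s(\nabla f,\nabla f)-2\langle\nabla f,\nabla P_sf\rangle+\frac{P_s(f^2)-(P_sf)^2+(P_sf-f)^2}{2s}\\
&\leq P_s|\nabla f|^2-|\nabla f|^2+2\langle\nabla f,\nabla f-\nabla P_sf\rangle+\frac{(P_sf-f)^2}{2s}.
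\end{align*}
Integrate against $\rho$. The last two terms contribute at most $C\sqrt s\,T^{-3/2}$. The first two contribute
\[
\int\big(H_{T+s}(o,x)-H_T(o,x)\big)|\nabla f|^2\,dx\leq\frac{Cs}{T^2},
\]
by \eqref{eq:logH} and \eqref{eq:moment}. This proves the second estimate.
\end{proof}

\end{document}
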